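\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathsf}
\newcommand{\sang}[1]{\langle #1\rangle}

\title{On the singularity of symmetric random matrices supported on regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $d$-regular graph $G$ on $n$ vertices with $d\ge C\log n$, the symmetric matrix $A$ with independent Rademacher entries on the edges of $G$ and on the diagonal, and zeros elsewhere, satisfies
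\[\PP[\det A=0]\le \exp(-cd).\]
No connectivity or expansion is assumed, and both inequalities are optimal up to the constants. For $G=K_n$, this is the theorem of Campos, Jenssen, Michelen, and Sahasrabudhe. We also prove that if $p\le 1/2$, $pd\ge C\log n$, and the least eigenvalue of $G$ is at least $-(1-p)d$, then the adjacency matrix of the $p$-random subgraph of $G$ is singular with probability at most $\exp(-cpd)$. This can fail for connected bipartite $G$.

The main ingredient is an entropic form of the median argument of Jain, Sah, and Sawhney, which we use to count kernel vectors modulo an exponentially large prime.
\end{abstract}

\maketitle

\section{Introduction}

Let $A_n$ be an $n\times n$ symmetric matrix with independent Rademacher entries on and above the diagonal. Costello, Tao, and Vu \cite{CTV} proved that $A_n$ is invertible with probability $1-o(1)$. Vershynin \cite{Ver} bounded the singularity probability by $\exp(-n^c)$. After several further works, among them that of Jain, Sah, and Sawhney \cite{JSS}, Campos, Jenssen, Michelen, and Sahasrabudhe \cite{CJMS} obtained $\exp(-cn)$, the symmetric counterpart of the theorem of Kahn, Koml\'os, and Szemer\'edi \cite{KKS}. Recently, Liang, Yu, and Yu \cite{LYY} extended the exponential bound to arbitrary independent entries whose atoms are bounded away from $1$, and the sharp rate for $A_n$ was announced in \cite{OAI}. For the sparse random graph $G(n,p)$, the threshold for invertibility is $p=\log n/n$ \cite{CV,BR}.

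In all these models, every off-diagonal entry is random. This paper concerns symmetric matrices whose random entries are confined to the edges of a \emph{fixed} sparse graph $G$. Examples are random band matrices, random signings of $G$, and the adjacency matrix of the random subgraph $G_p$, in which each edge is kept independently with probability $p$. Each row now sees only a few coordinates of a potential kernel vector, and the arithmetic structure of these coordinates can change from one part of $G$ to another.

Much less is known in this setting. Cook \cite{Cook} proved a singularity bound of $O(d^{-1/4})$ for non-symmetric sign matrices supported on $d$-regular patterns with strong expansion properties, provided that $d\ge C\log^2n$. Han \cite{Han}, who describes invertibility at sublinear bandwidth as a well-known open problem, treated symmetric band matrices of bandwidth $n^\alpha$ for $\alpha>2/3$. If $G$ can be partitioned into large cliques, as band graphs can, one may also combine \cite{LYY} with Schur complements. These results do not cover a general regular graph, which may have no short cycles and may have cuts consisting of a single edge.

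Our first result settles the invertibility problem for all regular graphs. Call an integer-valued random variable \emph{$p$-balanced} if it lies in each residue class modulo each odd prime with probability at most $1-p$. Thus a Rademacher variable is $1/2$-balanced, and $\operatorname{Ber}(p)$ is $p$-balanced for $p\le1/2$. Throughout, $n\ge2$, $p\in(0,1/2]$, $G$ is a simple $d$-regular graph on $[n]$, and $A$ is an $n\times n$ symmetric integer matrix whose entries on and above the diagonal are independent (and possibly constant).

\begin{theorem}\label{thm:main}
There are absolute constants $C,c>0$ such that the following holds. Suppose that $pd\ge C\log n$, and that $A_{vw}$ is $p$-balanced whenever $vw\in E(G)$ or $v=w$. Then
\[\PP[\det A=0]\le e^{-cpd}.\]
\end{theorem}

Next, we turn to adjacency matrices. The randomness on the diagonal can be dropped if $G$ is not too close to being bipartite.

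\begin{theorem}\label{thm:main-2}
There are absolute constants $C,c>0$ such that the following holds. Suppose that $pd\ge C\log n$, that the least eigenvalue of $G$ is at least $-(1-p)d$, and that $A_{vw}$ is $p$-balanced whenever $vw\in E(G)$. Then
\[\PP[\det A=0]\le e^{-cpd}.\]
In particular, this holds for the adjacency matrix of $G_p$.
\end{theorem}

\begin{remark}
(1) Both theorems are optimal up to the values of $C$ and $c$. With $\operatorname{Ber}(p)$ entries in the specified positions and zeros elsewhere, a given row vanishes with probability at least $(1-p)^{d+1}$. If $G$ is a disjoint union of cliques, $d\le\sqrt n$, and $pd\le c\log n$, then some row vanishes with probability $1-o(1)$.

(2) The eigenvalue hypothesis in Theorem~\ref{thm:main-2} cannot be deleted, even for connected $G$, as a construction of Goel, Kapralov, and Khanna \cite{GKK} shows. Form $d$ chains, each consisting of $\lceil2\log_2d\rceil$ copies of $K_{d,d}$ minus an edge. In each chain, join the deficient left vertex of each copy to the deficient right vertex of the next. Join a new left vertex $s$ to the start of every chain, and a new right vertex to the end of every chain. The resulting graph is $d$-regular and has $\Theta(d^2\log d)$ vertices. With probability $1-O(1/d)$, every chain loses a joining edge in $G_{1/2}$. Then $s$ and the left vertices preceding the first lost edges form a set with fewer neighbours than elements, so the adjacency matrix is singular. The same example shows that a non-symmetric matrix with $\operatorname{Ber}(1/2)$ entries on a regular pattern may be singular with high probability.

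(3) The remaining entries of $A$ are unrestricted. Hence the theorems also apply to $A+M$ for any fixed symmetric integer matrix $M$, and to any pattern containing $G$. For instance, in Theorem~\ref{thm:main-2}, $G_p$ has no integer eigenvalue with probability $1-e^{-\Omega(pd)}$.

(4) The proof is arithmetic. It requires integer entries, and it gives no useful bound on the smallest singular value.
\end{remark}

Our starting point is the key idea of \cite{JSS}: measure the structure of a vector by the \emph{median} over its parts, so that the less structured half provides anticoncentration while the more structured half makes the vector cheap to enumerate. In \cite{JSS}, the parts are blocks of coordinates, and structure is measured by the least common denominator or the threshold. We use conditional entropy instead, and take a separate median in each neighbourhood of $G$. The half of the neighbours of $v$ above the median suffices to control row $v$. The other half then yields a saving proportional to the total variation of the entropy along the edges of $G$ (Lemma~\ref{lem:median}).

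To see why this is needed, consider the expected size of the kernel modulo a prime $q=\exp(\Theta(pd))$. (Kernel counts over finite fields were used for random regular graphs by Huang \cite{Huang}.) By Fourier inversion, this is a sum over pairs $x,y\in\F_q^n$, dominated by the two ``phases'' $y=0$ and $x=0$. Comparing $G$ with complete bipartite graphs by the entropy method of Kahn \cite{Kahn} and Galvin and Tetali \cite{GT} loses a factor $\exp(O(n/d))$, since it allows each neighbourhood to choose its phase freely. The saving from the median pays for the boundary between the phases and removes this loss, provided that $G$ has no small cuts (Section~\ref{sec:median}). The local input is proved in Section~\ref{sec:local}. In Section~\ref{sec:proof}, we deal with small cuts by splitting off well-connected pieces and eliminating the other vertices, using at most one pivot from each piece.

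\subsection{Notation}
For a matrix $A$, $A[I,J]$ is the submatrix with rows $I$ and columns $J$, and $A[I]=A[I,I]$. We write $N(v)$ for the neighbourhood of $v$ in $G$, and $\partial X$ for the set of edges with exactly one end in $X$. Shannon entropy is denoted by $H$, logarithms are natural, and implied constants are absolute. The letter $q$ denotes a prime, $\ell=\log q$, and
\[\psi(t)=1-\cos(2\pi t/q)\in[0,2]\qquad(t\in\F_q).\]
The function $\psi$ has mean $1$ on $\F_q$. Since $2\psi(t)=|1-e^{2\pi it/q}|^2$, the map $t\mapsto(\sum_i\psi(t_i))^{1/2}$ is subadditive on $\F_q^D$.

\section{Preliminaries}

We use three standard facts about entropy (see, e.g., \cite{MT}). The first is Gibbs' inequality: for a random element $\zeta$ of a finite set and a positive function $F$ on that set,
\begin{equation}\label{eq:gibbs}
H(\zeta)+\EE\log F(\zeta)\le\log\sum_zF(z),
\end{equation}
with equality if the law of $\zeta$ is proportional to $F$. The second is Shearer's inequality: $H(u)\le\sum_Tc_TH(u_T)$ whenever the weights $c_T\ge0$ satisfy $\sum_{T\ni v}c_T\ge1$ for each coordinate $v$. The third is Han's inequality: if $h(j)$ is the average of $H(u_T)$ over the $j$-subsets $T$ of a fixed set, then $h(j)/j$ is non-increasing.

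The next lemma is the form in which the median enters.

\begin{lemma}\label{lem:half}
If $z_1\ge\dots\ge z_d$ and $z_1+\dots+z_{\lceil d/2\rceil}\le0$, then $\sum_iz_i\le-\frac13\sum_i|z_i|$.
\end{lemma}
\begin{proof}
Let $P$ be the sum of the positive terms; we may assume that $P>0$. Among the first $\lceil d/2\rceil$ terms, at most $\lfloor d/2\rfloor$ are negative, and these sum to at most $-P$. Each of the last $\lfloor d/2\rfloor$ terms is no larger than any of these, so the last terms also sum to at most $-P$. Thus the negative terms sum to at most $-2P$, which is equivalent to the claim.
\end{proof}

\begin{definition}
Let $\lambda$ be a positive integer. A set $S\subseteq[n]$ is \emph{$\lambda$-linked} if $|\partial X|\ge\lambda$ for every nonempty proper subset $X$ of $S$.
\end{definition}

\begin{lemma}\label{lem:cuts}
If $n\ge3$, $S$ is $\lambda$-linked, and $U$ is a random subset of $S$, then
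\[H(U)\le4\log n\cdot(2+\EE|\partial U|/\lambda).\]
\end{lemma}
\begin{proof}
Assume that $S\neq\emptyset$. Contract $[n]\setminus S$ to one vertex (a new vertex if $S=[n]$), and join this vertex to some vertex of $S$ by $\lambda$ extra edges. All cuts of the resulting multigraph have size at least $\lambda$. By Karger and Stein \cite{KS}, such a multigraph on $N$ vertices has at most $N^{2k}$ cuts of size at most $k\lambda$, for every positive integer $k$. Hence, for each integer $k\ge0$, at most $(n+1)^{2(k+1)}+1\le n^{3(k+1)}$ sets $U\subseteq S$ have $|\partial U|\le k\lambda$. Now apply \eqref{eq:gibbs} to $F(U)=n^{-4(\lceil|\partial U|/\lambda\rceil+1)}$, whose sum is at most $1$.
\end{proof}

Finally, we recall the deficiency form of Rado's theorem.

\begin{lemma}[{see \cite[Section~11.2]{Oxley}}]\label{lem:rado}
Let $C_1,\dots,C_m$ be finite families of vectors in a vector space of dimension $k$. Suppose that for every $I\subseteq[m]$, the span of $\bigcup_{i\notin I}C_i$ has codimension at most $|I|$. Then the space has a basis consisting of at most one vector from each $C_i$.
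\end{lemma}

\section{Anticoncentration modulo a large prime}\label{sec:local}

This section does not involve $G$. We fix $\tau\in(0,1]$, a positive integer $D$, and a prime $q$ with
\begin{equation}\label{eq:range}
D^{20}\le q\le\exp(c_1\tau D).
\end{equation}
Here $c_1>0$ is an absolute constant, taken sufficiently small in terms of all other constants in this section and the next. In particular, $\tau D$ and $q$ are large.

Let $\zeta^\tau\in\F_q^D$ have independent coordinates, each the reduction modulo $q$ of a difference of two independent Poisson variables of mean $\tau/2$. Each coordinate has Fourier transform $e^{-\tau\psi}$. For a subspace $R\subseteq\F_q^D$ of codimension $k$ with annihilator $R^\circ$, we therefore have
\begin{equation}\label{eq:fourier}
\PP[\zeta^\tau\in R]=q^{-k}\sum_{t\in R^\circ}\exp\Big(-\tau\sum_i\psi(t_i)\Big),
\end{equation}
which is non-increasing in $\tau$. Since $e^{-x}\le1-x/4$ on $[0,2]$, the atoms of each coordinate are at most $1-\tau/4$. Conditioning on all but $k$ suitable coordinates gives Odlyzko's bound
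\begin{equation}\label{eq:odlyzko}
\PP[\zeta^\tau\in R]\le e^{-\tau k/4}.
\end{equation}

\subsection{Subspaces of large codimension}
The following is a finite-field analogue of an inequality of Hunter, Kwan, Sauermann, and Sawhney \cite{HKSS}. The use of level sets goes back to Hal\'asz \cite{Hal}.

\begin{lemma}\label{lem:halasz}
If $R\subseteq\F_q^D$ has codimension $k\ge12$ and $\PP[\zeta^\tau\in R]\ge q^{-3}$, then
\[\PP[\zeta^{\tau/2}\in R]\ge e^{\tau k/400}\,\PP[\zeta^\tau\in R].\]
\end{lemma}
\begin{proof}
Let $E(t)=\sum_i\psi(t_i)$ and $Z=\sum_{t\in R^\circ}e^{-\tau E(t)}\ge q^{k-3}$. By \eqref{eq:fourier} and Jensen's inequality, it suffices to show that $E$ has mean at least $k/200$ under the probability measure $e^{-\tau E}/Z$ on $R^\circ$. Suppose not. By Markov's inequality, $\mc T=\{t\in R^\circ:E(t)\le k/100\}$ has at least $Z/2$ elements.

Choose $k$ coordinates which identify $R^\circ$ with $\F_q^k$. For $t\in\mc T$, at most $k/100$ of them lie outside the arc $(-q/4,q/4)$. Hence some $B\subseteq\mc T$ with $|B|\ge2^{-0.09k}|\mc T|$ lies in a product of $k$ arcs, each with at most $(q+1)/2$ elements. We may then regard $B$ as a subset of $\mathbb Z^k$ without changing $|B+B|$. Repeated compression in the coordinate directions (see \cite[Section~2]{GrT}) gives a down-set $B^*\subseteq\{0,\dots,q-1\}^k$ with $|B^*|=|B|$ and $|B^*+B^*|\le|B+B|$.

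The points $2a-e$, where $a\in B^*$ and $e\in\{0,1\}^k$ is supported on the support of $a$, are distinct elements of $B^*+B^*$. At most $2^kq^{k/2}\le|B|/2$ points of $B^*$ have fewer than $k/2$ nonzero coordinates. Thus $|B+B|\ge2^{k/2-1}|B|$. Since $E\le k/25$ on $B+B$, we obtain
\[Z\ge e^{-k/25}|B+B|\ge e^{-k/25}2^{0.41k-2}Z>Z,\]
a contradiction.
\end{proof}

\subsection{Structure theorem}
Let $r\in\{1,2\}$. We equip $\F_q^r$ with the bilinear form $\sang{x,x'}=xx'$ if $r=1$, and
\[\sang{(x,y),(x',y')}=xy'+x'y\]
if $r=2$; orthogonal complements refer to this form. For $u\in(\F_q^r)^D$ and $w\in\F_q^r$, let
\[E_u(w)=\sum_{i=1}^D\psi(\sang{u_i,w}),\qquad\rho_\tau(u)=q^{-r}\sum_{w}e^{-\tau E_u(w)}\ge q^{-2}.\]
Then $\rho_\tau(u)=\PP[\zeta^\tau\in R_u]$, where $R_u=\{\zeta\in\F_q^D:\sum_i\zeta_iu_i=0\}$.

\begin{proposition}\label{prop:structure}
There are absolute constants $C_0,c_0>0$ and a set $\mc R\subseteq(\F_q^r)^D$ with
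\[\sum_{u\in\mc R}\rho_\tau(u)^D\le10^{-6D}\]
such that the following holds. To each $u\notin\mc R$ we can assign a subspace $W\subseteq\F_q^r$ such that $s=|\{i:u_i\notin W\}|\le C_0/\tau$ and
\begin{equation}\label{eq:structure}
\sum_{w\in W^\perp}e^{-\tau E_u(w)}\le|W^\perp|e^{-c_0\tau s},\qquad\sum_{w\notin W^\perp}e^{-\tau E_u(w)}\le q^{-10}.
\end{equation}
\end{proposition}
\begin{proof}
Let $K=(32\cdot10^6)^4$ and $J=13K$, and fix $\theta\in(0,1/2]$ with $K^{4\theta J^2}\le2$. Write $\Lambda(u)=\rho_{\theta\tau}(u)/\rho_\tau(u)\ge1$.

\textbf{Step 1: Large $\Lambda$.} We count $u$ by sampling its linear relations, as in \cite{KKS}. Let $k(u)$ be the largest codimension in $\F_q^D$ of a subspace $R\subseteq R_u$ with $\PP[\zeta^\tau\in R]\ge\rho_\tau(u)/2$. By \eqref{eq:odlyzko} and Lemma~\ref{lem:halasz},
\begin{equation}\label{eq:k}
k(u)<D/2,\qquad k(u)\le12+400\tau^{-1}\log(2\Lambda(u)).
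\end{equation}
Fix $k<D/2$ and let $h=\lceil D/2\rceil$. Sample $h$ copies of $\zeta^{\theta\tau}$, followed by $D-k-h$ copies of $\zeta^\tau$, all independently. Suppose that $k(u)=k$, and that the samples drawn so far are linearly independent elements of $R_u$. The next sample lies in $R_u$ and outside their span with probability at least $\rho_{\theta\tau}(u)/2$ in the first stage, by \eqref{eq:odlyzko}. In the second stage this probability is at least $\rho_\tau(u)/2$, by the maximality of $k(u)$. On the other hand, any $D-k$ linearly independent vectors lie in $R_u$ for exactly $q^{rk}$ choices of $u$. Hence
\[\sum_{u:k(u)=k}\Lambda(u)^{D/2}(\rho_\tau(u)/2)^D\le q^{2k}.\]
By \eqref{eq:range} and \eqref{eq:k}, $q^{2k(u)}\le2^D(2\Lambda(u))^{D/4}$. Summing over $k$, we find that
\[\sum_u\Lambda(u)^{D/4}\rho_\tau(u)^D\le16^D.\]
We place in $\mc R$ all $u$ with $\Lambda(u)\ge K$; they contribute at most $(10^{-6}/2)^D$.

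\textbf{Step 2: Small $\Lambda$.} Suppose that $\Lambda(u)<K$. By Jensen's inequality, $E_u$ has mean at most $2\tau^{-1}\log K$ under the measure proportional to $e^{-\tau E_u}$. Therefore the set $\mc T=\{w:E_u(w)\le4\tau^{-1}\log K\}$, which is symmetric and contains $0$, satisfies $|\mc T|\ge q^r\rho_\tau(u)/2$. On the $J$-fold sumset $J\mc T$ we have $E_u\le C_0/\tau$, where $C_0=4J^2\log K$. Thus
\[|J\mc T|\le e^{\theta C_0}q^r\rho_{\theta\tau}(u)\le4K|\mc T|.\]
Let $W^\perp$ be the subgroup generated by $\mc T$. If $J\mc T\ne W^\perp$, then the Cayley graph generated by $\mc T$ contains a geodesic $0=g_0,g_1,\dots,g_J$. The sets $g_{3i}+\mc T$ with $3i<J$ would be more than $4K$ disjoint subsets of $J\mc T$, which is impossible. Hence $E_u\le C_0/\tau$ on $W^\perp$.

The mean of $E_u$ on $W^\perp$ is exactly $s$, so $s\le C_0/\tau$. Since $0\le E_u\le2s$ on $W^\perp$, convexity shows that the mean of $e^{-\tau E_u}$ there is at most $(1+e^{-2\tau s})/2\le e^{-c_0\tau s}$. This is the first bound in \eqref{eq:structure}. Note also that $\rho_\tau(u)\le2q^{-r}|\mc T|\le2/|W|$.

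\textbf{Step 3: The tail.} Let $\delta>0$ be a small absolute constant. We add to $\mc R$ those $u$ from Step~2 for which some $w\notin W^\perp$ has $E_u(w)\le\delta D$. All other $u$ satisfy the second bound in \eqref{eq:structure}, as $q^2e^{-\tau\delta D}\le q^{-10}$.

There are at most $q^{5+3C_0/\tau}\le2^D$ choices for $W$, $w$, and the positions and values of the $u_i\notin W$. There are at least $D/2$ other positions. If the entries in these positions are chosen uniformly from $W$, their products with $w$ are independent and uniform in $\F_q$. The mean of $e^{-\psi/\delta}$ on $\F_q$ is at most $1/q+O(\sqrt\delta)$. By Markov's inequality, the added vectors contribute at most
\[2^D\cdot|W|^De^D\big(1/q+O(\sqrt\delta)\big)^{D/2}\cdot(2/|W|)^D\le(10^{-6}/2)^D.\qedhere\]
\end{proof}

Since $\tau s\le C_0$ and $D\le q$, we have
\begin{equation}\label{eq:power}
(e^{-c_0\tau s}+3q^{-10})^D\le2e^{-c_0\tau sD}\le2q^{-30s}.
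\end{equation}
Taking $r=1$, and separating the cases $x\in\mc R$, $W=\F_q$, and $W=\{0\}$, we deduce that
\begin{equation}\label{eq:oned}
\sum_{x\in\F_q^D\setminus\{0\}}\rho_\tau(x)^D\le10^{-6D}+(1+q^{-10})^D+\sum_{s\ge1}2(Dq)^sq^{-30s}\le1+1/q.
\end{equation}

\subsection{Stars}
From now on, $r=2$. For $w=(x,y)$, let $Q(w)=xy$. The \emph{type} of $w$ is $\ms O$ if $w=0$, $\ms X$ if $x\ne0=y$, $\ms Y$ if $x=0\ne y$, and $\ms M$ (mixed) otherwise. The type of a subspace is the most common type of its elements; all but a proportion $2/q$ of its elements have this type. The two coordinate axes satisfy $W=W^\perp$.

For $u\in(\F_q^2)^D$, let $a(u,w)=|\{i:\sang{u_i,w}\ne0\}|$, and let $\chi(u)$ be the proportion of pairs $\{i,i'\}$ for which $u_i$ and $u_{i'}$ have different types. Given nonzero $b_0,\dots,b_D\in\F_q$, define
\begin{equation}\label{eq:phi}
\varphi(u,w)=\tau E_u(w)+\tau\psi(b_0Q(w))+\frac\tau D\sum_{i=1}^D\psi(b_iQ(u_i))-\frac{a(u,w)}D-\chi(u).
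\end{equation}
The last two terms are needed only for Theorem~\ref{thm:main-2}. A \emph{pattern} is a sequence of types $\sigma=(\sigma_0,\dots,\sigma_D)$. It is \emph{pure} if it is identically $\ms X$ or identically $\ms Y$. Let
\[z(\sigma)=q^{-2D}\sum_{u}\Big(\sum_we^{-\varphi(u,w)}\Big)^D,\]
where $w$ ranges over vectors of type $\sigma_0$, and each $u_i$ over vectors of type $\sigma_i$.

\begin{proposition}\label{prop:star}
We have $z(\sigma)\le1$ for the two pure patterns, and
\[\sum_{\sigma\text{ not pure}}z(\sigma)^{1/3}\le q^{-1/4}.\]
\end{proposition}
\begin{proof}
The first claim holds because $\varphi=0$ on pure patterns. For the second, write $z=z_{\mc R}+\sum_Wz_W$, according to whether $u\in\mc R$ or $u$ is assigned the subspace $W$. We have $z_{\mc R}(\sigma)\le(e^210^{-6})^D$, so the sum of $z_{\mc R}(\sigma)^{1/3}$ over all $4^{D+1}$ patterns is at most $e^{-D}\le1/q$.

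Fix $W$ and $\sigma$, and let $j$ be the number of $i\in[D]$ for which $\sigma_i$ is not the type of $W$. The number of $u$ with pattern $\sigma$ and exactly $s$ entries outside $W$ is at most
\[(Dq^2)^s|W|^D(2/q)^{j-s}\le q^{4s}|W|^D(2/q)^j.\]
For such $u$, we have $D\chi(u)\le2j$, and $a(u,w)\le s$ for $w\in W^\perp$. By \eqref{eq:structure} and \eqref{eq:power},
\[\Big(\sum_we^{-\tau E_u(w)+a(u,w)/D}\Big)^D\le2|W^\perp|^De^sq^{-30s}.\]
Since $|W||W^\perp|=q^2$, these $u$ contribute at most $2q^{-20s}(15/q)^j$ to $z_W(\sigma)$.

We now improve this bound for $s=0$. If a subspace has type $\ms M$ and $b\ne0$, then $\psi(bQ)$ has mean at least $1-q^{-1/2}\ge1/2$ on it, by the evaluation of Gauss sums. Hence $e^{-\tau\psi(bQ)}$ has mean at most $1-\tau/8$ on it. There are three cases in which we gain.
\begin{itemize}
\item If $\sigma_0$ is not the type of $W^\perp$, the sum over $w$ gives an extra factor $(3/q)^D$.
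\item If $W^\perp$ has type $\ms M$, the sum over $w$ gives an extra factor $(1-\tau/8+3q^{-10})^D$.
\item If $W=\F_q^2$, the sums over the $D-j$ entries of type $\ms M$ give an extra factor $(1-\tau/8)^{D-j}$.
\end{itemize}
By \eqref{eq:range}, each of these factors is at most $2^jq^{-20}$. Thus $z_W(\sigma)=O(q^{-20}(30/q)^j)$ unless $W$ is an axis and $\sigma_0$ is its type. In that case $z_W(\sigma)=O((15/q)^j)$, and $j\ge1$ if $\sigma$ is not pure.

There are $q+3$ subspaces, and at most $4(3D)^j$ patterns for given $W$ and $j$. As $t\mapsto t^{1/3}$ is subadditive, the sum in question is $O(q^{-1}+q^{1-20/3}+Dq^{-1/3})$, which is at most $q^{-1/4}$.
\end{proof}

\section{Median entropy}\label{sec:median}

We return to the graph $G$. A \emph{configuration} $u$ assigns a vector $u_v=(x_v,y_v)\in\F_q^2$ to each vertex. Fix nonzero multipliers $b_{vw}=b_{wv}$ and $b_v$ in $\F_q$, and write $\psi_{vw}=\psi(b_{vw}\sang{u_v,u_w})$. Let $a_v$ be the number of $w\in N(v)$ with $\sang{u_v,u_w}\ne0$, and let $\chi_v$ be the proportion of pairs in $N(v)$ whose types differ. Define
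\[\mc E=\sum_{vw\in E(G)}\psi_{vw},\qquad\mc L=\sum_v\psi(b_vx_vy_v),\qquad\mc B=\sum_v\Big(\frac{a_v}d+\chi_v\Big),\]
and
\[\Psi=2\tau\mc E+\tau\mc L-\mc B/3.\]
For $S\subseteq[n]$, let $\Omega_S$ be the set of configurations with $y_v=0$ for all $v\notin S$. The goal of this section is the following estimate.

\begin{proposition}\label{prop:partition}
Let $D=\lfloor d/12\rfloor$ and $\tau\in(0,1]$. Suppose that $n^{20}\le q\le\exp(c_1\tau D)$, that $\lambda\ell\ge200d\log n$, and that $S$ is $\lambda$-linked. Then, for every vertex $v_0$,
\[q^{-n}\sum_{u\in\Omega_S}e^{-\Psi(u)}\le n^9,\qquad q^{-n}\sum_{u\in\Omega_S:\,u_{v_0}=0}e^{-\Psi(u)}\le n^9q^{-1/8}.\]
\end{proposition}

The hypotheses imply \eqref{eq:range}, and also that $n$ and $d/\log n$ are large. Let $Z$ be either of the two left-hand sides, and let $u$ be a random configuration in the corresponding range of summation, with law proportional to $e^{-\Psi}$. Let $\xi$ record the types of all the $u_v$. By the equality case of \eqref{eq:gibbs},
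\begin{equation}\label{eq:logZ}
\log Z=H(\xi)+H(u\mid\xi)-\EE\Psi-n\ell.
\end{equation}

\subsection{Anticoncentration via the median}
In this subsection and the next, we fix a value of $\xi$. All entropies and expectations involving $u$ refer to the conditional law.

Let $L\subseteq[n]$ contain each vertex independently with probability $1/3$, independently of $u$. Define
\[\alpha_v=\EE_LH(x_v\mid u_{L\setminus v}),\qquad\gamma_v=\ell-\EE_LH(y_v\mid x_v,u_{L\setminus v}).\]
Both numbers lie in $[0,\ell]$. Moreover, $\alpha_v=0$ if $x_v=0$, and $\gamma_v=\ell$ if $y_v=0$; these conditions are determined by $\xi$. Set
\[\mc A=\sum_v\EE_LH(u_v\mid u_{L\setminus v})=n\ell+\sum_v(\alpha_v-\gamma_v),\qquad\Delta=\frac1d\sum_v\sum_{w\in N(v)}|\alpha_w-\gamma_v|.\]

By the Chernoff bound, any fixed set of at least $\lceil d/2\rceil-1$ vertices contains at least $D$ elements of $L$ with probability at least $1-n^{-3}$. Consequently:
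\begin{itemize}
\item[$(*)$] For $k\le D$, a uniformly random $k$-subset of such a set can be coupled with $L$ so that it is contained in $L$ with probability at least $1-n^{-3}$.
\end{itemize}

\begin{lemma}\label{lem:median}
We have $\mc A\le n\ell-\Delta/3+3\tau\EE\mc E+O(1)$.
\end{lemma}
\begin{proof}
Fix $v$. We first claim that every $D$-subset $T\subseteq N(v)$ satisfies
\begin{equation}\label{eq:row}
\frac{H(x_T)}D+H(y_v\mid x_v,u_T)\le\ell+\frac1q+\tau\sum_{w\in N(v)}\EE\psi_{vw}.
\end{equation}
This is clear if $\xi$ forces $x_T=0$. Otherwise, $x'=(b_{vw}x_w)_{w\in T}$ is nonzero almost surely. We have $\psi_{vw}=\psi(x'_wy_v+c_w)$, where $c_w$ is determined by $(x_v,u_T)$. Since $e^{-\tau\psi}$ is the Fourier transform of a probability measure,
\[\sum_{t\in\F_q}\prod_{w\in T}e^{-\tau\psi(x'_wt+c_w)}\le q\,\PP[\zeta^\tau\cdot x'=0]=q\rho_\tau(x').\]
By \eqref{eq:gibbs}, it follows that
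\[H(y_v\mid x_v,u_T)\le\ell+\EE\log\rho_\tau(x')+\tau\sum_{w\in T}\EE\psi_{vw}.\]
Also, $H(x')+D\,\EE\log\rho_\tau(x')\le1/q$ by \eqref{eq:gibbs} and \eqref{eq:oned}. This proves \eqref{eq:row}.

Now let $N'$ consist of the $\lceil d/2\rceil$ neighbours of $v$ with the largest values of $\alpha_w$, and average \eqref{eq:row} over the $D$-subsets $T$ of $N'$. By the chain rule, $H(x_T)\ge\sum_{w\in T}H(x_w\mid u_{T\setminus w})$. Given $w\in T$, the set $T\setminus w$ is uniform in $N'\setminus w$. Hence, by $(*)$, the average of $H(x_T)/D$ is at least $|N'|^{-1}\sum_{w\in N'}\alpha_w-\ell n^{-3}$. Similarly, the average of $H(y_v\mid x_v,u_T)$ is at least $\ell-\gamma_v-\ell n^{-3}$. Therefore
\[\frac1{|N'|}\sum_{w\in N'}(\alpha_w-\gamma_v)\le\eta_v:=\frac1n+\tau\sum_{w\in N(v)}\EE\psi_{vw}.\]
Applying Lemma~\ref{lem:half} to the $d$ numbers $\alpha_w-\gamma_v-\eta_v$, we get
\[\sum_{w\in N(v)}(\alpha_w-\gamma_v)\le-\frac13\sum_{w\in N(v)}|\alpha_w-\gamma_v|+\frac43d\eta_v.\]
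To finish, sum over $v$, divide by $d$, and use the regularity of $G$.
\end{proof}

\subsection{Reduction to stars}
For each $v$, let $T$ be a uniformly random $D$-subset of $N(v)$, listed in increasing order. Let $\sigma_{v,T}$ be the pattern of types of $(u_v,u_T)$. Let $\varphi_{v,T}$ be the value of \eqref{eq:phi} at $((b_{vw}u_w)_{w\in T},u_v)$, with coefficients $b_v$ and $(b_wb_{vw}^{-2})_{w\in T}$, and let $z_{v,T}$ be the corresponding function $z$. By regularity,
\begin{equation}\label{eq:sumphi}
\sum_v\EE_T\varphi_{v,T}=2\tau(D/d)\mc E+2\tau\mc L-\mc B.
\end{equation}

\begin{lemma}\label{lem:stars}
For each fixed value of $\xi$,
\[H(u)\le n\ell+\EE\Psi-\frac\Delta9+\frac1{3D}\sum_v\EE_T\log z_{v,T}(\sigma_{v,T})+O(1).\]
\end{lemma}
\begin{proof}
Revealing $u_L$ first, we have $H(u)\le\EE_LH(u_L)+\frac23\mc A$. By Shearer's inequality,
\[H(u_L)\le\frac1d\sum_vH(u_{L\cap N(v)}).\]
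Given that $|L\cap N(v)|=j\ge D$, Han's inequality bounds the mean of $H(u_{L\cap N(v)})$ by $(j/D)\EE_TH(u_T)$. The event $j<D$ has probability at most $n^{-3}$. Using this together with $(*)$, we obtain
\[\EE_LH(u_L)\le\frac13\sum_v\frac{\EE_TH(u_T)}D+O(1),\qquad\mc A\le\sum_v\EE_TH(u_v\mid u_T)+O(1).\]
Next, apply \eqref{eq:gibbs} first to $u_v$ given $u_T$, and then to $u_T$. This gives
\[\frac{H(u_T)}D+H(u_v\mid u_T)\le2\ell+\EE\varphi_{v,T}+\frac1D\log z_{v,T}(\sigma_{v,T}).\]
Combining these bounds with \eqref{eq:sumphi},
\[\EE_LH(u_L)+\frac{\mc A}3\le\frac23n\ell+\EE\Big[\tau\mc E+\tau\mc L-\frac{\mc B}3\Big]+\frac1{3D}\sum_v\EE_T\log z_{v,T}(\sigma_{v,T})+O(1).\]
The remaining term $\mc A/3$ is bounded by Lemma~\ref{lem:median}.
\end{proof}

\subsection{The boundary between the phases}
It remains to pay for $H(\xi)$. We do so by predicting the local patterns from a level set of the entropy, whose boundary is controlled by $\Delta$.

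\begin{proof}[Proof of Proposition~\ref{prop:partition}]
\textbf{Step 1: A level set.} Fix $\xi$, and let $f_v=(\alpha_v+\gamma_v)/2$. Since
\[\int_{\ell/4}^{\ell/2}|\partial\{v:f_v\le t\}|\,dt\le\sum_{vw\in E(G)}|f_v-f_w|\le\frac{d\Delta}2,\]
we can choose $t\in[\ell/4,\ell/2)$, as a function of $\xi$, so that $U=\{v:f_v\le t\}$ satisfies
\begin{equation}\label{eq:boundary}
|\partial U|\le2d\Delta/\ell.
\end{equation}
If $y_v=0$, then $f_v\ge\ell/2$, so $v\notin U$. In particular, $U\subseteq S$.

Call a pure pattern \emph{wrong at $v$} if it is identically $\ms X$ and $v\in U$, or identically $\ms Y$ and $v\notin U$. We have just seen that $\sigma_{v,T}$ is never wrong in the first way. If it is wrong in the second way, then $\alpha_v=0$ and $f_v>\ell/4$, so $\gamma_v>\ell/2$. If fewer than half of the neighbours of $v$ have type $\ms Y$, this happens with probability at most $2^{-D}$ over $T$. Otherwise, $\alpha_w=0$ for at least half of the neighbours, and $v$ contributes at least $\ell/4$ to $\Delta$. Hence
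\begin{equation}\label{eq:wrong}
\sum_v\PP_T[\sigma_{v,T}\text{ is wrong at }v]\le n2^{-D}+4\Delta/\ell.
\end{equation}

\textbf{Step 2: The entropy of $\xi$.} Now let $\xi$ be random. As $U$ is a function of $\xi$, Shearer's inequality gives
\begin{equation}\label{eq:Hxi}
H(\xi)\le H(U)+\frac1D\sum_v\EE_TH(\sigma_{v,T}\mid U).
\end{equation}
By Lemma~\ref{lem:cuts} and \eqref{eq:boundary}, $H(U)\le8\log n+\EE\Delta/25$.

Fix $v$, $T$, and $U$. Give weight $\omega(\sigma)=1/n$ to the wrong pure pattern, weight $1$ to the other pure pattern, and weight $q^{1/8}$ to each remaining pattern. By Proposition~\ref{prop:star}, $\sum_\sigma\omega(\sigma)z_{v,T}(\sigma)^{1/3}\le1+2/n$. Applying \eqref{eq:gibbs} and averaging over $U$, we obtain
\begin{align*}
H(\sigma_{v,T}\mid U)+\frac13\EE\log z_{v,T}(\sigma_{v,T})\le\frac2n&+\log n\cdot\PP[\sigma_{v,T}\text{ is wrong at }v]\\
&-\frac\ell8\PP[\sigma_{v,T}\text{ is not pure}].
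\end{align*}

\textbf{Step 3: Conclusion.} Average Lemma~\ref{lem:stars} over $\xi$, and substitute it and \eqref{eq:Hxi} into \eqref{eq:logZ}. By the last display and \eqref{eq:wrong},
\[\log Z\le8\log n+O(1)-\Big(\frac19-\frac1{25}-\frac{4\log n}{D\ell}\Big)\EE\Delta-\frac\ell{8D}\sum_v\PP[\sigma_{v,T}\text{ is not pure}].\]
The coefficient in parentheses is positive, so $Z\le n^9$. If $u_{v_0}=0$, then $\sigma_{v,T}$ is not pure whenever $v_0\in T$. The last sum is then at least $d\cdot D/d=D$, and so $Z\le n^9q^{-1/8}$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:main-2}}\label{sec:proof}

Let $\tau=p/48$ and $D=\lfloor d/12\rfloor$. By Bertrand's postulate, we may choose a prime $q$ with
\[\tfrac12\exp(c_1\tau D)\le q\le\exp(c_1\tau D).\]
Let $\lambda=\lfloor\ell/(32p)\rfloor$. Then $\ell=\Theta(pd)$ and $\lambda=\Theta(d)$. Since $pd\ge C\log n$ with $C$ large, we have
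\begin{equation}\label{eq:parameters}
q\ge n^{500},\qquad\lambda\ell\ge200d\log n,\qquad e^{p\lambda}\le q^{1/32}.
\end{equation}
From now on, all matrices are reduced modulo $q$. It suffices to show that $A$ is singular over $\F_q$ with probability at most $q^{-1/16}$.

\subsection{Counting kernel vectors}
Let $\Phi=\frac p2(\mc E+\mc L)$ in the setting of Theorem~\ref{thm:main}, and $\Phi=\frac p2\mc E$ in the setting of Theorem~\ref{thm:main-2}.

\begin{lemma}\label{lem:compare}
For every configuration and every choice of multipliers, $\Phi\ge\Psi$.
\end{lemma}
\begin{proof}
This is immediate in the setting of Theorem~\ref{thm:main}. In the other setting, let $\mu$ be the number of vertices of type $\ms M$. Since $\mc L\le2\mu$, it suffices to prove that $\mu\le8\mc B/p$.

Let $\pi(v)$ be a most common type in $N(v)$, and let $j_v$ be the number of neighbours of $v$ of other types. Note that $j_v\le d\chi_v$. Define $g:[n]\to\{-1,0,1\}$ as follows.
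\begin{itemize}
\item If $v$ has type $\ms M$ and $\pi(v)=\ms M$, let $g_v=1$ if $y_v/x_v\in\{1,\dots,(q-1)/2\}$, and $g_v=-1$ otherwise.
\item If $v$ has type $\ms M$ and $\pi(v)=\ms O$, let $g_v=1$.
\item If $v$ has type $\ms O$ and $\pi(v)=\ms M$, let $g_v=-1$.
\end{itemize}
In all other cases, let $g_v=0$. Suppose that $vw$ is an edge such that $\sang{u_v,u_w}=0$, $w$ has type $\pi(v)$, and $v$ has type $\pi(w)$. Then $g_v+g_w=0$, because orthogonal mixed vectors have opposite slopes. At most $\sum_v(a_v+j_v)\le d\mc B$ edges are not of this form. By the eigenvalue hypothesis,
\[pd\sum_vg_v^2\le\sum_{vw\in E(G)}(g_v+g_w)^2\le4d\mc B.\]
Finally, a mixed vertex with $g_v=0$ has $\pi(v)\in\{\ms X,\ms Y\}$, and hence $a_v\ge d/4$. Thus $\mu\le4\mc B/p+4\mc B\le8\mc B/p$.
\end{proof}

\begin{lemma}\label{lem:kernel}
Let $S$ be $\lambda$-linked, let $J\subseteq[n]\setminus S$, and let $M$ be a fixed $n\times n$ matrix over $\F_q$. The expected size of the left kernel of $(A+M)[S,[n]\setminus J]$ is at most $e^{p|\partial J|}n^9$. If row $v_0$ and column $v_0$ are deleted for some fixed $v_0\in S$, then the expected size is at most $e^{p|\partial J|}n^9q^{7/8}$.
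\end{lemma}
\begin{proof}
Let $\zeta$ be $p$-balanced, and let $\zeta'$ be an independent copy. Then $\zeta-\zeta'\ne0$ in $\F_q$ with probability at least $p$. Let $b$ be distributed as $\zeta-\zeta'$ conditioned on this event. For $t\in\F_q$,
\[|\EE e^{2\pi it\zeta/q}|=\big(1-\EE\psi(t(\zeta-\zeta'))\big)^{1/2}\le e^{-\frac p2\EE\psi(bt)}\le\EE e^{-\frac p2\psi(bt)}.\]
Since $y^{\ms T}Ax=\sum_{v<w}A_{vw}\sang{u_v,u_w}+\sum_vA_{vv}x_vy_v$, it follows that
\[\big|\EE e^{2\pi iy^{\ms T}(A+M)x/q}\big|\le\EE_be^{-\Phi(u)}\]
for random nonzero multipliers whose law does not depend on $u$. (In the setting of Theorem~\ref{thm:main-2}, take $b_v=1$.) By Fourier inversion, the first expected size is at most
\[q^{-(n-|J|)}\,\EE_b\sum_{u\in\Omega_S:\,x_J=0}e^{-\Phi(u)}.\]
As $y_J=0$, replacing $x_J$ by an arbitrary vector affects only the terms of $\Phi$ indexed by $\partial J$, and so increases $\Phi$ by at most $p|\partial J|$. Averaging over the $q^{|J|}$ replacements bounds the display by $e^{p|\partial J|}q^{-n}\EE_b\sum_{u\in\Omega_S}e^{-\Phi(u)}$. The first claim now follows from Lemma~\ref{lem:compare} and Proposition~\ref{prop:partition}.

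For the second claim, the sum is further restricted to $u_{v_0}=0$, and the normalization is larger by a factor of $q$. We then use the second bound in Proposition~\ref{prop:partition}.
\end{proof}

\subsection{Eliminating small cuts}
We now complete the proof. The extension of a principal submatrix to an invertible one, used in Step~3, is standard; it also plays a role in \cite{LYY}.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:main-2}]
\textbf{Step 1: Decomposition.} Call $P\subseteq[n]$ a \emph{piece} if it is inclusion-minimal among the nonempty sets with $|\partial P|<\lambda$. Every piece is $\lambda$-linked. Let $P_1,\dots,P_m$ be a maximal family of disjoint pieces, and let $S=[n]\setminus\bigcup_iP_i$. By maximality, $S$ contains no piece, so $S$ is $\lambda$-linked as well.

\textbf{Step 2: Many pieces are available as pivots.} For $I\subseteq[m]$, let $P_I=\bigcup_{i\in I}P_i$, and let $\mc K_I$ be the left kernel of $A[S,[n]\setminus P_I]$. Since $|\partial P_I|\le\lambda|I|$, Lemma~\ref{lem:kernel} and \eqref{eq:parameters} give $\EE|\mc K_I|\le n^9q^{|I|/32}$. By Markov's inequality and a union bound,
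\[\PP[\dim\mc K_I>|I|\text{ for some }I]\le\frac{n^9}q\big(1+q^{-31/32}\big)^m\le\frac{3n^9}q.\]
This event depends only on the rows of $A$ indexed by $S$. We condition on these rows, and assume that it does not occur.

\textbf{Step 3: Choosing the pivots.} Consider the quotient of $\F_q^S$ by the column space of $A[S]$. Let $C_i$ be the family of images of the columns of $A[S,P_i]$. The span of $\bigcup_{i\notin I}C_i$ has codimension $\dim\mc K_I\le|I|$. By Lemma~\ref{lem:rado}, there is a set $S'$, with at most one vertex in each $P_i$, such that the columns of $A[S,S']$ give a basis of the quotient. We choose $S'$ as a function of the rows on which we have conditioned.

We claim that $A[S\cup S']$ is invertible, whatever the values of its other entries. Let $(z,z')\in\F_q^S\times\F_q^{S'}$ lie in its kernel. The rows indexed by $S$ show that $z'=0$, since the columns of $A[S,S']$ are independent in the quotient. By symmetry, $z$ then lies in the left kernel of $A[S,S\cup S']$. This matrix has full row rank, so $z=0$.

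\textbf{Step 4: The pieces.} Let $P_i'=P_i\setminus S'$ and $V_i=S\cup S'\cup P_1'\cup\dots\cup P_i'$, so that $A[V_0]$ is invertible and $V_m=[n]$. If $A[V_{i-1}]$ is invertible, then $A[V_i]$ is singular exactly when the Schur complement $A[P_i']+M_i$ is singular, where
\[M_i=-A[P_i',V_{i-1}]\,A[V_{i-1}]^{-1}A[V_{i-1},P_i'].\]
Condition further on all entries outside $A[P_i']$. This fixes $M_i$, while $A[P_i']$ retains its original law. Apply Lemma~\ref{lem:kernel} to the $\lambda$-linked set $P_i$, with $J=[n]\setminus P_i$. Since $|P_i\setminus P_i'|\le1$, the kernel of $A[P_i']+M_i$ has expected size at most $q^{1/32}n^9q^{7/8}$. A singular matrix has at least $q$ kernel vectors, so $A[P_i']+M_i$ is singular with probability at most $n^9q^{-3/32}$.

Summing over the first $i$ for which $A[V_i]$ is singular, we conclude that
\[\PP[\det A\equiv0\pmod q]\le3n^9q^{-1}+n^{10}q^{-3/32}\le q^{-1/16}\le e^{-cpd}.\qedhere\]
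\end{proof}

\end{document}
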